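\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\PSL}{\mathbf{PSL}}
\newcommand{\PSp}{\mathbf{PSp}}
\newcommand{\GG}{\mathbf{G}_2}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\piY}{\pi_1Y}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
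\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Higher Teichm\"uller spaces for orbifolds beyond positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E40, 57M50; Secondary 30F60, 53C07, 15B48.}
\keywords{Higher Teichm\"uller space, Orbifold, Anosov representation, Total positivity, Higgs bundle}

\begin{document}

\begin{abstract}
We construct higher Teichm\"uller spaces that contain no positive representation. Let $n\geq4$ and let $Y$ be a closed hyperbolic $2$-orbifold, of any genus, with a cone point whose order is large in terms of $n$. We prove that the space of representations of $\piY$ in $\PGL(n,\R)$ has connected components, other than the Hitchin component, which are open balls and consist entirely of Anosov representations. Their number tends to infinity with the order of the cone point. We give a nearly sharp criterion for the Anosov property on these components, and applications to the symplectic groups and to $\GG$.
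\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Higher Teichm\"uller spaces}

The hyperbolic structures on a closed surface fill out a connected component of the space of representations of its fundamental group in $\PGL(2,\R)$. Following Wienhard \cite{Wie}, a component of a representation space $\Rep(\Gamma,G)$ is called a \emph{higher Teichm\"uller space} if all its points are discrete and faithful. For surface groups, the first examples were the components of Hitchin \cite{Hit}, by theorems of Labourie \cite{Lab} and Fock and Goncharov \cite{FG}, and the spaces of maximal representations \cite{BIW}. Guichard and Wienhard \cite{GW} traced both to a common notion of positivity, and positive representations are now known to form higher Teichm\"uller spaces \cite{GLW,BGLPW}. The guiding conjecture is that positivity, in $G$ or in a subgroup of tube type, accounts for all higher Teichm\"uller spaces of surface groups \cite{BCGGO}. For $G=\PGL(n,\R)$, the positive representations are the Hitchin representations.

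Alessandrini, Lee and Schaffhauser \cite{ALS} extended this theory to $2$-orbifolds. They showed that the Hitchin component $\Hit(\piY,\PGL(n,\R))$ of a hyperbolic orbifold $Y$ is an open ball and a higher Teichm\"uller space. Their work leaves open whether it is the only one. For triangle reflection groups and $n=3$, Lee, Lee and Stecker \cite{LLS} proved that no other component consists of Anosov representations. In this paper, we show that the situation changes completely for $n\geq4$.

\subsection{Results}

Throughout, $G=\PGL(n,\R)$ and $Y$ is a closed connected $2$-orbifold of negative Euler characteristic, not necessarily orientable. We write $P_k$ for the stabilizer of a $k$-plane in $\R^n$.

\begin{theorem}[Section \ref{sec:examples}]\label{thm:main}
For all $n\geq4$ and $N\geq1$ there is an integer $m_0$ with the following property. If $Y$ has a cone point or a corner reflector of order at least $m_0$, then $\Rep(\piY,G)$ has at least $N$ connected components such that:
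\begin{enumerate}
\item each is homeomorphic to an open ball, of the same dimension as $\Hit(\piY,G)$;
\item all their representations are $P_1$-Anosov, discrete, faithful and strongly irreducible;
\item none of their representations is positive, even on a subgroup of finite index.
\end{enumerate}
\end{theorem}

The bound $m_0$ does not depend on the genus of $Y$ or on its other singular points. So the characterization of higher Teichm\"uller spaces by positivity fails for cocompact Fuchsian groups of every genus, and one cone point is enough to break it. The conjecture for torsion-free groups is not affected.

The components are indexed by local data. A \emph{type} is a sequence $\bb=(b_1,\dots,b_{n-1})$ of positive integers with $b_i=b_{n-i}$. Its \emph{frequencies} $a_1>\dots>a_n$ are defined by $a_i-a_{i+1}=2b_i$ and $a_{n+1-i}=-a_i$. Thus $a_1=|\bb|:=\sum b_i$. A \emph{ramification datum}, also denoted by $\bb$, assigns a type $\bb(y)$ to each cone point and corner reflector $y$. We call $y$ \emph{ramified} if $\bb(y)\neq(1,\dots,1)$, and we require that its order then satisfies $m_y>12|\bb(y)|$.

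\begin{theorem}[Section \ref{sec:section}]\label{thm:ball}
Each ramification datum determines a connected component $\Hit_\bb(\piY,G)$ of $\Rep(\piY,G)$. It is homeomorphic to $\Hit(\piY,G)$, and its representations are strongly irreducible. The rotation around a ramified point of order $m$ is sent to an element with eigenvalues $e^{\sqrt{-1}\pi a_j/m}$, up to a common scalar.
\end{theorem}

We call $\Hit_\bb(\piY,G)$ a \emph{ramified Hitchin component}. Given a type $\bb$, let $Z$ be a real matrix with eigenvalues $\sqrt{-1}\,a_j$ and let $v$ be a cyclic vector for $Z$. The osculating flags of the curve $t\mapsto e^{tZ}v$ form a $\pi$-periodic curve $\eta_\bb$, well defined up to a linear change of coordinates. The function
\[
W_k(t):=e^{tZ}(v\wedge Zv\wedge\dots\wedge Z^{k-1}v)\wedge(v\wedge Zv\wedge\dots\wedge Z^{n-k-1}v)\in\Lambda^n\R^n\simeq\R
\]
is non-zero exactly when the $k$-plane of $\eta_\bb(t)$ is transverse to the $(n-k)$-plane of $\eta_\bb(0)$. We say that $\bb$ is \emph{$k$-transverse} if $W_k$ has no zero in $(0,\pi)$. The main point of the paper is that this one trigonometric polynomial governs the whole non-compact component.

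\begin{theorem}[Section \ref{sec:anosov}]\label{thm:criterion}
For each type $\bb$ there is an integer $m(\bb)$ with the following property. Suppose that every ramified point $y$ has order at least $m(\bb(y))$, and let $1\leq k\leq n-1$.
\begin{enumerate}
\item If the types of all ramified points are $k$-transverse, then every representation in $\Hit_\bb(\piY,G)$ is $P_k$-Anosov.
\item If $W_k$ changes sign in $(0,\pi)$ for some ramified point, then no representation in $\Hit_\bb(\piY,G)$ is $P_k$-Anosov.
\end{enumerate}
\end{theorem}

For $n\geq4$, every type $(b,1,\dots,1,b)$ is $1$-transverse, and Theorem \ref{thm:main} follows. For $n\leq3$, only the trivial type is. We do not compute $m(\bb)$, and we do not decide the borderline case where $W_k$ vanishes without changing sign.

\subsection{Applications}

If $Y$ is orientable of positive genus, a generic point of $\Hit_\bb(\piY,G)$ is Zariski dense (Proposition \ref{prop:zariski}). So the components of Theorem \ref{thm:main} are not induced from a smaller group. We also obtain arbitrarily many higher Teichm\"uller spaces without positive representations for $\PSp(2p,\R)$, $p\geq2$, and for the split group $\GG$ (Corollary \ref{cor:groups}).

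\subsection{Earlier work and method}

Theorem \ref{thm:ball} adapts the construction of \cite{Hit,ALS}; see \cite{NS,BAG} for related orbifold and parabolic versions. Some individual points of our components belong to families studied before. For $n=4$ and type $(b,1,b)$, the origin is a variation of Hodge structure of the kind shown to be Anosov by Filip \cite{Fil}; see also \cite{Zha}. For $n$ odd and type $(b,1,\dots,1,b)$, it has the shape of Collier's Higgs bundles \cite{Col}. Bronstein and Davalo \cite{BD} found non-compact families of non-Hitchin Anosov representations of surface groups, and Weisman \cite{Wei} obtains Anosov representations as Dehn fillings close to a given cusped representation. To our knowledge, these works do not give an entire component of positive dimension in $\PGL(n,\R)$.

Our proof joins the component to a cusped Fuchsian representation by letting the cone angles tend to zero (Section \ref{sec:cusps}). We show that positivity persists along the way on all configurations that stay out of the deep part of the cusps (Section \ref{sec:height}). Closedness of this property rests on the collar lemma of \cite{BGLPW}, and openness on nested diamonds, as in \cite{BT}. The key step is Lemma \ref{lem:sandwich}: a locally positive orbit of flags under a rotation is always trapped near a curve $\eta_\bb$, however degenerate the orbit may be. Its proof is inspired by the control polygons of spline theory \cite{Kar}. This lemma controls the geodesics that wind around a cone point, uniformly over the component.

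\section{Ramified Hitchin components}

We take $\Rep(\piY,G)$ to be the space of conjugacy classes of completely reducible representations. The components considered here contain only irreducible ones, so they are also components of $\Hom(\piY,G)/G$.

When $Y$ is orientable, let $Y^*$ be the orbifold obtained by removing the ramified points. If there are $s\geq1$ of them, then $\chi(Y^*)\leq\min(-\frac16,\,2-s)\leq-\frac{s}{12}$. Hence
\begin{equation}\label{eq:euler}
\chi(Y^*)+\sum_{y\ \mathrm{ramified}}\beta_y<0\qquad\text{whenever } 0\leq\beta_y<\tfrac1{12}.
\end{equation}

\subsection{The ramified Hitchin section}\label{sec:section}

Write $Y\simeq[\Sigma\backslash X]$, where $X$ is a closed Riemann surface and $\Sigma$ is a finite group of holomorphic or anti-holomorphic transformations. By \cite[Sections 3 and 4]{ALS}, $\Rep(\piY,G)$ is homeomorphic to the moduli space of polystable $\Sigma$-equivariant $G$-Higgs bundles on $X$. The Hitchin map $F$ sends it continuously to the vector space
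\[
\cB_Y=\bigoplus_{d=2}^nH^0(X;K_X^d)^\Sigma,
\]
and $\Hit(\piY,G)$ is the image of the section $q\mapsto(\cE_{\mathrm{can}},\phi(q))$, with $\phi(q)=\tilde e+\sum q_d\otimes e_{d-1}$. Here $\cE_{\mathrm{can}}$ is the $\mathfrak{sl}(n,\C)$-bundle associated with the torus bundle whose simple root bundles all equal $K_X$. The matrix $\tilde e$ is a principal nilpotent supported on the subdiagonal, and $e_{d-1}$ is supported on the $(d-1)$-th superdiagonal.

Pull the ramification datum back to $X$ and set
\[
D_i:=\sum_{x\in X}(b_i(x)-1)\,x,\qquad \cL_i:=K_X(-D_i).
\]
Let $\cE_\bb$ be the Lie algebra bundle with simple root bundles $\cL_1,\dots,\cL_{n-1}$. It is the bundle of traceless endomorphisms of $L_1\oplus\dots\oplus L_n$, where $L_iL_{i+1}^{-1}=\cL_i$. It coincides with $\cE_{\mathrm{can}}$ away from the divisors $D_i$. The $\Sigma$-action extends to $\cE_\bb$ because the $D_i$ are invariant, and the Cartan involution extends because $D_i=D_{n-i}$. By \eqref{eq:euler}, applied to the orientation cover with $\beta_y=b_i(y)/m_y$, every $\cL_i$ has positive degree.

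\begin{lemma}\label{lem:stable}
For $q\in\cB_Y$, the field $\phi(q)$ extends holomorphically to $\cE_\bb$. As a $\PGL(n,\C)$-Higgs bundle, $(\cE_\bb,\phi(q))$ is stable and has no non-trivial automorphism. The same is true on every finite unramified cover of $X$.
\end{lemma}

\begin{proof}
The entries of $\tilde e$ become the canonical sections of $\mathcal O(D_i)$. An entry of $q_d\otimes e_{d-1}$ is a section of $K_X^d(-\sum_{i\in I}D_i)$, where $I$ consists of $d-1$ consecutive indices. Above a ramified point of order $m$, the invariant differential $q_d$ vanishes to order at least $m-d$. Since $m>|\bb|$, we have $m-d\geq\sum_{i\in I}(b_i-1)$. So the entry is holomorphic.

For $q=0$, the invariant subbundles are the $L_j\oplus\dots\oplus L_n$. The degrees of the $L_j$ decrease strictly, so the Higgs bundle is stable. A diagonal automorphism carries $\lambda\phi(q)$ to $\phi((\lambda^dq_d)_d)$. As stability is open and invariant under scaling of the Higgs field, it holds for all $q$.

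An automorphism preserves the Harder--Narasimhan filtration $L_1\subset L_1\oplus L_2\subset\cdots$. At a general point, it is therefore an element of the upper triangular subgroup of $\PGL(n,\C)$ that centralizes the sum of $\tilde e$ and an upper triangular matrix. Such an element is unipotent, hence trivial by \cite[Theorem 1.2]{Kos}. These arguments apply equally on a cover.
\end{proof}

We obtain a continuous section $s_\bb:\cB_Y\to\Rep(\piY,G)$ of $F$, and we define $\Hit_\bb(\piY,G)$ to be its image. We call $s_\bb(0)$ the \emph{origin}.

\begin{proof}[Proof of Theorem \ref{thm:ball}]
The image of a continuous section is closed and homeomorphic to $\cB_Y$. By Lemma \ref{lem:stable}, its representations are irreducible with trivial centralizer, and remain so on subgroups of finite index. Above a ramified point of order $m$, the rotation acts on the fiber of $\cL_i$ by $e^{\pm2\pi\sqrt{-1}\,b_i/m}$. This gives the eigenvalues. It remains to prove that the image is open.

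Suppose that $Y$ is orientable of genus $g$, and let $c_y$ be the rotation around the cone point $y$. By Weil \cite{Weil}, near an irreducible representation $\rho$ with trivial centralizer, $\Rep(\piY,G)$ is a manifold of dimension
\[
(2g-2)\dim G+\sum_y\dim\big(\text{conjugacy class of }\rho(c_y)\big).
\]
At an unramified point, $\rho(c_y)$ has the same eigenvalues as for a Hitchin representation. At a ramified point, it is regular, as it is for a Hitchin representation, because $m_y>|\bb(y)|\geq n-1$. So this dimension is that of $\Hit(\piY,G)$, namely $\dim\cB_Y$. The image is open by invariance of domain.

If $Y$ is not orientable, let $Y^+$ be its orientation cover. The classes $[\rho]$ whose restriction lies in $\Hit_\bb(\pi_1Y^+,G)$ form an open set. Such a $\rho$ has the same restriction as $s_\bb(F(\rho))$. This restriction has trivial centralizer, so it has at most one extension to $\piY$. The open set is therefore the image of $s_\bb$.
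\end{proof}

\subsection{From cone points to cusps}\label{sec:cusps}

From here to the end of Section \ref{sec:height}, $Y$ is orientable and has at least one ramified point. We give $Y^*$ its complete hyperbolic metric of finite area, and view $\Gamma^*:=\pi_1Y^*$ as a lattice in $\PSL(2,\R)$. The group $\piY$ is the quotient of $\Gamma^*$ by the relations $c_y^{m_y}=1$, where $c_y$ is the primitive parabolic element around the ramified point $y$. Let $\rho_0:\Gamma^*\to G$ be the composition of the inclusion with the principal representation.

\begin{proposition}\label{prop:path}
There is a path $(\rho_\tau)_{0\leq\tau\leq1}$ in $\Hom(\Gamma^*,G)$ from $\rho_0$ to the origin of $\Hit_\bb(\piY,G)$, such that $\rho_\tau(c_y)$ is represented by $e^Z$ for a real matrix $Z$ with eigenvalues $\sqrt{-1}\,\pi\tau a_j(y)/m_y$.
\end{proposition}

\begin{proof}
Consider conformal metrics $g_i|dz|^2$, $1\leq i\leq n-1$, on the complement of the cone points, satisfying the Toda system
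\begin{equation}\label{eq:toda}
(\log g_i)_{z\bar z}=2g_i-g_{i-1}-g_{i+1},\qquad g_i=g_{n-i},\qquad g_0=g_n=0.
\end{equation}
Let $A$ be the traceless diagonal $1$-form with $A_{i+1}-A_i=\frac12(\partial-\bar\partial)\log g_i$. Then
\begin{equation}\label{eq:conn}
d+A+\sum_i\sqrt{g_i}\,(E_{i+1,i}\,dz+E_{i,i+1}\,d\bar z)
\end{equation}
is a flat connection. It preserves the real structure $(v_1,\dots,v_n)\mapsto(\bar v_n,\dots,\bar v_1)$, and so defines a flat $G$-bundle.

We seek solutions for which $\log g_i-2(\beta_i-1)\log|z|$ is continuous at each cone point. Here $\beta_i=\tau b_i(y)/m_y$ if $y$ is ramified, and $\beta_i=1/m_y$ otherwise. For $\tau=1$, the harmonic metric of $(\cE_\bb,\tilde e)$ is diagonal, by uniqueness, and provides such a solution.

\emph{Bounds.} Let $g^+$ and $g^-$ be the solutions of $(\log g)_{z\bar z}=g$ with cone angles $2\pi\min_i\beta_i$ and $2\pi\max_i\beta_i$ respectively. They exist by \eqref{eq:euler} and \cite{Tro}. Set $r_i=i(n-i)/2$, so that $2r_i-r_{i-1}-r_{i+1}=1$. We claim that
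\begin{equation}\label{eq:bounds}
r_i\,g^-\leq g_i\leq r_i\,g^+ .
\end{equation}
This is a maximum principle of the kind used in \cite{DL}. The functions $f_i=\log(g_i/r_ig^+)$ are bounded above. At a point where $f_i$ is the largest of them, \eqref{eq:toda} gives $(f_i)_{z\bar z}\geq g^+(e^{f_i}-1)$. Hence $\max(0,f_1,\dots,f_{n-1})$ is subharmonic, and extends subharmonically across the cone points. It is therefore constant, and the inequality excludes a positive constant. The lower bound is proved in the same way.

\emph{Continuation.} After subtracting the logarithmic singularities, the system takes the form $\Delta u=\mathsf C(H_ie^{u_i})_i+f$ on the closed surface $|Y|$. Here $\mathsf C$ is the Cartan matrix, $f$ is smooth, and the positive functions $H_i$ lie in $L^p$ for some $p>1$, locally uniformly in $\tau\in(0,1]$. The data depend continuously on $\tau$. The linearized operator $W^{2,p}\to L^p$ has index zero. It is injective, as one sees by multiplying by $\mathsf C^{-1}$ and integrating by parts. By \eqref{eq:bounds}, solutions are bounded in $W^{2,p}$, locally uniformly in $\tau$. So the solution at $\tau=1$ continues along $(0,1]$, and the symmetry $g_i=g_{n-i}$ is kept by local uniqueness.

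At an unramified cone point, $\log g_i$ is bounded, hence smooth, in the orbifold chart. So the holonomy of \eqref{eq:conn} is a representation $\rho_\tau$ of $\Gamma^*$. Near a ramified point, use the coordinate $\zeta=\log z$. As $z\to0$, we have $g_i\to0$ and $\partial_\zeta\log g_i\to\beta_i$ in this coordinate. On small circles, \eqref{eq:conn} therefore converges to a constant diagonal connection, with $A_{i+1}-A_i=\sqrt{-1}\,\beta_i\,d\theta$. This gives the eigenvalues of $\rho_\tau(c_y)$. They are distinct for $\tau>0$, so the real logarithm $Z$ exists.

Finally, as $\tau$ decreases to $0$, the metrics $g^\pm$ increase and are bounded by the complete solution $g$ on $Y^*$, by the Schwarz lemma. Their areas converge to that of $g$, by the Gauss--Bonnet formula. So $g^\pm\to g$. By \eqref{eq:bounds} and elliptic estimates, $g_i\to r_ig$ smoothly on compact sets away from the cone points. The holonomy of this limit is $\rho_0$, which is unipotent on each $c_y$.
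\end{proof}

\section{Positive flags}

\subsection{Diamonds}

We write $F^k$ for the $k$-plane of a complete flag $F$ in $\R^n$. We say that $F'$ is \emph{$k$-transverse} to $F$ if $F'^k\oplus F^{n-k}=\R^n$, and \emph{transverse} if this holds for all $k$.

Fix a basis, and let $E^+$ and $E^-$ be its ascending and descending flags. Let $U_{>0}$ be the semigroup of totally positive lower unitriangular matrices. The set $D=U_{>0}E^+$ is a \emph{diamond} with extremities $E^\pm$. Changing the sign of every other basis vector gives the \emph{opposite} diamond $D^\vee$. A tuple of flags is \emph{positive} if, in some basis, it has the form
\[
(E^+,\ u_1E^+,\ u_1u_2E^+,\ \dots,\ u_1\cdots u_lE^+,\ E^-),\qquad u_i\in U_{>0}.
\]
We use the following standard facts \cite{Lus,FG,GLW}.
\begin{enumerate}
\item[(P1)] Let $K_k(D)\subset\mathbf P(\Lambda^k\R^n)$ be the open simplex of vectors with positive coordinates. Then $D$ is the set of flags $F$ with $F^k\in K_k(D)$ for all $k$. The closure $\ov D$ is connected and contains the coordinate flags. For $F\in\ov{D^\vee}$, the linear form $\,\cdot\wedge F^{n-k}$ on $\Lambda^k\R^n$ has non-negative coordinates, up to a global sign. In particular, flags of $D$ are transverse to flags of $\ov{D^\vee}$.
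\item[(P2)] Positivity is preserved by dihedral permutations and by passing to subtuples. Positive tuples form a union of connected components of the space of pairwise transverse tuples.
\item[(P3)] Regard a positive tuple with at least three members as cyclically ordered. Each arc $[F,F']$ has a diamond $D[F,F']$, with extremities $F$ and $F'$, which contains the members interior to the arc. Complementary arcs have opposite diamonds. Replacing the interior members of an arc by any one flag of its diamond gives a positive tuple. If an arc lies in the interior of another, the closure of its diamond lies in the diamond of the other.
\end{enumerate}
We say that a diamond $D'$ is \emph{$k$-nested} in $D$ if $\ov{K_k(D')}\subset K_k(D)$. This relation is open and transitive.

\begin{lemma}\label{lem:nested}
If every flag of $\ov{D'}$ is $k$-transverse to every flag of $\ov{D^\vee}$, then $D'$ is $k$-nested in $D$. In particular, this holds for all $k$ if $\ov{D'}\subset D$.
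\end{lemma}

\begin{proof}
Pair the non-negative Pl\"ucker vector of $F'^k$, in the basis of $D'$, with the non-negative linear form of $F^{n-k}$, in the basis of $D$. This function does not vanish on the connected set $\ov{D'}\times\ov{D^\vee}$, so it has constant sign. Its values at coordinate flags are the $k\times k$ minors of the change of basis, up to positive factors.
\end{proof}

\subsection{Model curves}

Let $Z$ be a real matrix with a cyclic vector $v$. The \emph{model curve} of $(Z,v)$ is the curve $\eta(t)$ of osculating flags of $e^{tZ}v$. It is \emph{positive on an interval} if it sends increasing tuples of that interval to positive tuples. We then write $\Delta[s,t]$ for the diamond $D[\eta(s),\eta(t)]$ containing $\eta((s,t))$.

\begin{lemma}\label{lem:model}
There is $\eps_n>0$, depending only on $n$, such that if $Z$ has spectral radius at most $\eps$, then $\eta$ is positive on every interval of length $\eps_n/\eps$. Moreover, for a fixed model curve, $\ov{\Delta[-\delta,\delta]}$ shrinks to $\eta(0)$ as $\delta\to0$.
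\end{lemma}

\begin{proof}
By rescaling and translating, we may assume that $\eps=1$ and that the interval is centered at $0$. In the basis $(v,Zv,\dots,Z^{n-1}v)$, the matrix $Z$ is a companion matrix with bounded entries. So for $|t|\leq\eps_n$ we can write $e^{tZ}=u(t)b(t)$, with $u$ lower unitriangular and $b$ upper triangular with positive diagonal. Then $\eta(t)=u(t)E^+$, and $u^{-1}u'$ is supported on the subdiagonal, where it is positive. Expanding in iterated integrals in each exterior power shows that $u(s)^{-1}u(t)\in U_{>0}$ for $s<t$. This proves positivity.

A flag of $\Delta[-\delta,\delta]$ has the form $u(-\delta)u_1E^+$, where $u_1u_2=u(-\delta)^{-1}u(\delta)$ and $u_1,u_2\in U_{>0}$. The entries of $u_1$ are bounded by those of $u_1u_2$, which tends to the identity.
\end{proof}

\subsection{Trapping an orbit}

\begin{lemma}\label{lem:polygon}
Let $(F_0,\dots,F_n)$ be positive. The flag $Q$ defined by $Q^k=F_1^1+\dots+F_k^1$ lies in $D[F_0,F_n]$.
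\end{lemma}

\begin{proof}
By (P1), it suffices to show that, for $u_1,\dots,u_k\in U_{>0}$ and $k\leq n$, all coordinates of
\[
\omega(u_1,\dots,u_k):=u_1e_1\wedge u_1u_2e_1\wedge\dots\wedge u_1\cdots u_ke_1
\]
are positive. This vector equals $u_1(e_1\wedge\omega(u_2,\dots,u_k))$. By induction, $e_1\wedge\omega(u_2,\dots,u_k)$ has non-negative coordinates, and its coefficient on $e_1\wedge\dots\wedge e_k$ is positive. The matrix $\Lambda^ku_1$ is non-negative and has a positive first column.
\end{proof}

\begin{lemma}\label{lem:sandwich}
Let $r\geq1$ and $R=r+n$. Let $C=e^Z$, and let $F$ be a flag such that $(C^iF)_{-R\leq i\leq R+n}$ is positive. Then a generator $v$ of $F^1$ is cyclic for $Z$. If the model curve $\eta$ of $(Z,v)$ is positive on $[-R,R+n]$, then
\[
D[C^{-r}F,C^rF]\subset\Delta[-R,R].
\]
\end{lemma}

\begin{proof}
Set $F_i=C^iF$ and $v_i=C^iv$. By the previous proof with $k=n$, some $n$ consecutive vectors $v_i$ are independent. So $v$ is cyclic for $C$, hence for $Z$.

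The flags $F_i$ and $\eta(i)$ have the same line $\R v_i$. Let $Q_i$ be the flag spanned successively by $v_{i+1},\dots,v_{i+n-1}$. By Lemma \ref{lem:polygon}, it lies both in $D[F_i,F_{i+n}]$ and in $\Delta[i,i+n]$. By (P3), the two tuples
\[
(Q_{-R},\,F_{-r},\,F_r,\,Q_r,\,Q_R)\qquad\text{and}\qquad(\eta(-R),\,Q_{-R},\,Q_r,\,\eta(R),\,Q_R)
\]
are positive. The diamond $D[Q_{-R},Q_r]$ is the same for both, since it is opposite to the diamond with these extremities that contains $Q_R$. The first tuple shows that it contains $D[F_{-r},F_r]$. The second shows that it is contained in $\Delta[-R,R]$.
\end{proof}

\section{Positivity up to a height}\label{sec:height}

All constants in this section are independent of the lattice $\Gamma^*$.

\subsection{Heights and walls}

For each parabolic point of $\Gamma^*$, choose an upper half-plane coordinate in which it is $\infty$ and its stabilizer is generated by $z\mapsto z+1$. By Shimizu's lemma, the horoballs $\{\operatorname{Im}z>1\}$ are pairwise disjoint. The \emph{height} of a point of $\HH$ is $\log\operatorname{Im}z$ inside these horoballs and $0$ outside. This is a $1$-Lipschitz invariant function, proper modulo $\Gamma^*$. A point is \emph{thick} if its height is less than $1$. The height of a subset of $\HH$ is the supremum of the heights of its points. The height of a finite subset of $\partial\HH$ is the largest height of a geodesic joining two of its points.

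Triangles in $\HH$ are $1$-thin. So if a path consists of $l$ geodesic arcs of height at most $h$, the geodesic with the same endpoints, possibly ideal, has height at most $h+l$.

An \emph{axis} is the axis of a hyperbolic element of $\Gamma^*$. Every axis contains thick points. An axis is \emph{adapted} to a unit tangent vector if it crosses the geodesic of that vector at distance less than $1/10$ from the base point, at an angle differing from $\pi/2$ by less than $1/10$. The vector then specifies the side \emph{ahead} of the axis. Two axes adapted to the same geodesic at times differing by at least $2$ have disjoint closures.

\begin{lemma}\label{lem:walls}
There is a universal constant $h_0$ such that every unit vector based at height at most $1$ has an adapted axis of height at most $h_0$.
\end{lemma}

\begin{proof}
Closed geodesics are dense in the unit tangent bundle of $Y^*$. Choose one that passes very close to the base point and is almost perpendicular to the vector. Let $M$ be a large number. Consider the excursions of this geodesic above height $2$ whose horizontal displacement exceeds $M$. Replace each of them by the geodesic arc with the same endpoints in $Y^*$ and displacement in $(M-1,M]$. Both arcs make an angle $O(1/M)$ with the vertical at their endpoints.

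The new closed curve is unchanged near the base point, and its height is at most $\log M+O(1)$. It is a broken geodesic with exterior angles $O(1/M)$ and at most two breaks in each arc of length $1$. Its lift is therefore $C^1$-close to an axis, with error $O(1/M)$. A universal value of $M$ suffices.
\end{proof}

By compactness, there is an invariant family $\cW$ of co-oriented axes of height at most $h_0$, made of finitely many $\Gamma^*$-orbits, which contains an axis adapted to each vector with thick base point. We call its members \emph{walls}.

Let $\cA\subset\partial\HH$ be the set of attracting fixed points $\gamma^+$ of hyperbolic elements of $\Gamma^*$. An element of $G$ is \emph{loxodromic} if the moduli $\lambda_1\geq\dots\geq\lambda_n$ of its eigenvalues are distinct. Given $\rho\in\Hom(\Gamma^*,G)$, let $\xi(\gamma^+)$ be the attracting flag of $\rho(\gamma)$, whenever $\rho(\gamma)$ is loxodromic. Note that a geodesic ending at $\gamma^+$ has height at least that of the axis of $\gamma$.

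\begin{definition}
The representation $\rho$ is \emph{$h$-transverse} if $\xi(x)$ and $\xi(y)$ are defined and transverse for each pair of distinct points $x,y\in\cA$ of height at most $h$. It is \emph{$h$-positive} if, in addition, $\xi$ sends cyclically ordered finite subsets of $\cA$ of height at most $h$ to positive tuples. It is \emph{$\eps$-narrow} if the image of each primitive parabolic element is represented by $e^Z$, with $Z$ real of spectral radius at most $\eps$.
\end{definition}

The representation $\rho_0$ is $h$-positive for all $h$, since the Veronese flag curve is positive.

\subsection{Closedness}

We use the collar lemma of Beyrer, Guichard, Labourie, Pozzetti and Wienhard \cite[Introduction]{BGLPW}, in the following form. Let $A,B\in\PSL(n,\R)$ be loxodromic, with attracting and repelling flags $a^\pm$ and $b^\pm$. If $(a^+,b^-,a^-,b^+,Ba^+,Ab^+)$ is positive, then for all $k$,
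\begin{equation}\label{eq:collar}
\frac{\lambda_{k+1}}{\lambda_k}(A)<1-\frac{\lambda_{n-k+1}\cdots\lambda_n}{\lambda_1\cdots\lambda_k}(B).
\end{equation}

\begin{proposition}\label{prop:closed}
Let $h\geq h_0$. A limit of $(h+7)$-positive representations is $h$-positive.
\end{proposition}

\begin{proof}
Let $\rho_i\to\rho$, with flag maps $\xi_i$. By (P2), it suffices to prove that $\rho$ is $h$-transverse.

Let $\delta$ have an axis of height at most $h$. By Lemma \ref{lem:walls}, this axis is crossed by the axis of an element $\sigma$, of height at most $h_0$. Replacing $\sigma$ by its inverse if necessary, the points $(\delta^+,\sigma^-,\delta^-,\sigma^+,\sigma^N\delta^+,\delta^N\sigma^+)$ are cyclically ordered for large even $N$. They lie on a connected union of four axes of height at most $h$. So \eqref{eq:collar} applies to $\rho_i(\delta^N)$ and $\rho_i(\sigma^N)$. As the latter sequence is bounded, $\rho(\delta)$ is loxodromic, and $\xi_i(\delta^+)\to\xi(\delta^+)$.

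Now let $x$ and $y=\delta^+$ form a pair of height at most $h$. Conjugating $\sigma$ by a power of $\delta$, we may assume that its axis $w$ separates $x$ from $y$. Let $p,q$ be the endpoints of $w$, and fix $N$ so large that $w'=\delta^Nw$ is disjoint from $w$. Let $\sigma'=\delta^N\sigma\delta^{-N}$. Translating the axis of $\delta$ by large positive and negative powers of $\sigma'$, we find two axes $w_p$ and $w_q$ that cross $w'$, such that both endpoints of $w_p$ lie between $p$ and $\delta^{2N}p$, and both endpoints of $w_q$ lie between $q$ and $\delta^{2N}q$. The geodesic $xy$, the axis of $\delta$, and the axes $w$, $w'$, $\delta^{2N}w$, $w_p$, $w_q$ have connected union. So their endpoints form a positive tuple for each $\rho_i$.

Let $D_i$ be the diamond with extremities $\xi_i(p)$ and $\xi_i(q)$ that contains $\xi_i(y)$. The limits $\xi(p)$ and $\xi(q)$ are transverse. After passing to a subsequence, we may therefore choose bases defining $D_i$, with $E^+=\xi_i(p)$, which converge to a basis defining a diamond $D$. By (P3), $\rho_i(\delta^N)$ maps $\ov{D_i}$ into $D_i$. By Lemma \ref{lem:nested}, its minors of any given size have the same sign, so $\rho_i(\delta^{2N})$ is totally positive. Hence $T=\rho(\delta^{2N})$ is invertible and totally non-negative in the limit basis.

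We claim that $T_{k+1,k}>0$ for all $k$. Otherwise $T$ is block upper triangular \cite{And}, so $\xi(\delta^{2N}p)^k=\xi(p)^k$. Let $z$ be an endpoint of $w_p$. We have $\xi_i(z)=u_iE^+$ and $\xi_i(\delta^{2N}p)=u_iu_i'E^+$, with $u_i,u_i'\in U_{>0}$. By the Cauchy--Binet formula, each minor of $u_i$ on the first $k$ columns is at most the corresponding minor of $u_iu_i'$. The latter tend to $0$, except for the principal one, which is $1$. So $\xi(z)^k=\xi(p)^k$ for both endpoints $z$ of $w_p$. This is impossible, because these two flags are the attracting and repelling flags of a loxodromic element. Using $w_q$, we see in the same way that $T_{k,k+1}>0$.

By the Gantmacher--Krein criterion \cite{And}, a power of $T$ is totally positive. Its attracting flag $\xi(y)$ then lies in $D$, by the Perron--Frobenius theorem and (P1). Since $\xi(x)\in\ov{D^\vee}$, the flags $\xi(x)$ and $\xi(y)$ are transverse.
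\end{proof}

\subsection{Steps along a geodesic}

Let $\ell$ be an oriented geodesic. Suppose that $\ell(s)$ and $\ell(s')$ are thick, that $s'\geq s+2$, and that $\ell([s+2,s'-2])$ contains no thick point. If walls $w$ and $w'$ are adapted to $\ell$ at times $s$ and $s'$, we call $(w,w')$ a \emph{step} along $\ell$. Its height is that of $\ell([s,s'])$.

Two walls adapted to $\ell$ at thick times differing by at least $2$ are joined by a chain of steps: insert thick times as long as possible. Steps of bounded height have bounded length, so they fall into finitely many $\Gamma^*$-orbits. A step of height greater than $3$ makes a single deep excursion into a horoball. If $x,y\in\R$ are the endpoints of $\ell$ in the corresponding coordinate, we call $j=\lfloor|y-x|\rfloor$ its \emph{winding}. The height of the step is then $\log(|y-x|/2)$.

\begin{lemma}\label{lem:steps}
Set $R=n+10$. There are $h_1\geq h_0$ and $\eps_1>0$, depending only on $n$, with the following property. If $\rho$ is $h_1$-positive and $\eps_1$-narrow, there is an equivariant family of diamonds $D(w)$, $w\in\cW$, whose extremities are the flags at the endpoints of $w$, such that each step $(w,w')$ satisfies one of the following conditions.
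\begin{enumerate}
\item[(a)] $\ov{D(w')}\subset D(w)$.
\item[(b)] The step has winding $j>2R$ around a cusp. There is a model curve, for the logarithm $Z$ of the image of a generator of its stabilizer, such that
\[
D(w)^\vee\subset\Delta[-R,R]\qquad\text{and}\qquad D(w')\subset\Delta[j-R,j+R].
\]
\end{enumerate}
In case \textup{(b)}, if the model curve is positive on $[-R,j+R]$, then \textup{(a)} holds as well.
\end{lemma}

\begin{proof}
Fix a radius $d$, to be chosen in terms of $n$. Call \emph{cluster} a finite family of axes of height at most $h_0$, each of which either meets a given ball of radius $d$ centered at a thick point, or crosses a member of the family that does. The endpoints of a cluster have height at most $h_1:=\max(h_0,d+1)+5$. So $\xi$ is positive on them.

Given a wall $w$, choose an axis of height at most $h_0$ crossing it, and let $z$ be its endpoint ahead of $w$. Define $D(w)$ to be the diamond containing $\xi(z)$. Any two choices form a cluster with $w$, so they give the same diamond. Thus $D(w)$ is equivariant, and in every cluster containing $w$ it is the diamond of the arc ahead of $w$.

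Choose $h_2>3$, depending on $n$, so that steps of height greater than $h_2$ have winding $j>2R$ and satisfy the estimate below. A step of height at most $h_2$ has bounded length. For $d$ large, its two walls form a cluster, and (a) follows from (P3).

Consider now a step of height greater than $h_2$, and use the coordinate of its cusp. By symmetry, assume that $\ell$ goes from $x$ to $y>x$, and let $c(z)=z+1$. The points $\ell(s)$ and $\ell(s')$ have imaginary part between $e^{-1}$ and $e$. For $h_2$ large, $\ell$ is almost vertical near these points. It follows that the arc behind $w$ lies in $[x-4,x+4]$ and the arc ahead of $w'$ lies in $[y-4,y+4]$.

Let $p$ be an endpoint of $w$. For $d$ large, the axes $c^iw$ with $|i|\leq R+n$ form a cluster together with $c^{-j}w'$. The arc behind $w$ and the arc ahead of $c^{-j}w'$ both lie in $(p-10,p+10)$. By (P3), $D(w)^\vee$ and $\rho(c)^{-j}D(w')$ are contained in $D[\xi(c^{-10}p),\xi(c^{10}p)]$. Take $\eps_1=\eps_n/(2R+n)$. By Lemma \ref{lem:model}, we may apply Lemma \ref{lem:sandwich} with $F=\xi(p)$ and $r=10$. Both diamonds then lie in $\Delta[-R,R]$, which gives (b).

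If the model curve is positive on $[-R,j+R]$, then (P3) gives $\ov{\Delta[j-R,j+R]}\subset\Delta[-R,R]^\vee\subset D(w)$.
\end{proof}

\subsection{Propagation of positivity}

\begin{theorem}\label{thm:propagation}
There is $\eps_2\in(0,\eps_1]$, depending only on $n$, such that every representation joined to $\rho_0$ by a path of $\eps_2$-narrow representations is $h_1$-positive.
\end{theorem}

\begin{proof}
Set $h=h_1+7$. Steps of height at most $h$ have winding at most $2e^h$. Choose $\eps_2\leq\eps_1$ with $\eps_n/\eps_2\geq2e^h+2R$. We first show that if $\rho$ is $h_1$-positive and $\eps_2$-narrow, then all representations near $\rho$ are $h$-transverse.

By Lemmas \ref{lem:model}, \ref{lem:steps} and \ref{lem:nested}, $D(w')$ is $k$-nested in $D(w)$ for every $k$ and every step $(w,w')$ of height at most $h$. There are finitely many orbits of walls and of such steps. So, for $\rho'$ near $\rho$, the diamonds deform equivariantly and all these inclusions persist.

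Let $\delta$ have an axis of height at most $h$, and let $w$ be a wall adapted to this axis at a thick point. For $N$ large, a chain of steps joins $w$ to $\delta^Nw$. So $\rho'(\delta^N)$ maps $\ov{K_k(D(w))}$ into $K_k(D(w))$, for every $k$. By the Perron--Frobenius theorem, $\rho'(\delta)$ is loxodromic and its flags satisfy
\begin{equation}\label{eq:PF}
\xi(\delta^+)^k\in K_k(D(w)),\qquad \,\cdot\wedge\xi(\delta^-)^{n-k}\ \text{has no zero on }K_k(D(w)).
\end{equation}
Now let $\ell$ be a geodesic of height at most $h$ from $\gamma^-$ to $\delta^+$. It is asymptotic to the axes of $\gamma$ and $\delta$, and both adaptedness and thickness are open conditions. Translating by powers of $\gamma$ and $\delta$, we find a wall $w_1$ adapted to both $\ell$ and the axis of $\gamma$, and a later wall $w_2$ adapted to both $\ell$ and the axis of $\delta$, all at thick points. A chain of steps along $\ell$ gives $K_k(D(w_2))\subset K_k(D(w_1))$. By \eqref{eq:PF}, $\xi(\delta^+)$ and $\xi(\gamma^-)$ are transverse. So $\rho'$ is $h$-transverse.

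Finally, let $(\rho_\tau)$ be a path as in the statement. Let $\tau_*$ be the supremum of the times up to which $\rho_\tau$ is $h$-positive. Then $\rho_{\tau_*}$ is $h_1$-positive, by Proposition \ref{prop:closed} or because $\tau_*=0$. By the above, $\rho_\tau$ is $h$-transverse for $\tau$ near $\tau_*$. By (P2) and continuity, it is $h$-positive for these $\tau$. So $\tau_*$ is the end of the path, and the final representation is $h$-positive.
\end{proof}

\section{The Anosov property}\label{sec:anosov}

We now prove Theorem \ref{thm:criterion}. The Anosov property is unchanged by passing to a subgroup of finite index \cite{GW2}, so we may assume that $Y$ is orientable. We may also assume that there is a ramified point, by \cite{ALS}.

Let $\rho\in\Hit_\bb(\piY,G)$, viewed as a representation of $\Gamma^*$. After conjugation, it is joined to the origin by a path of representations of $\piY$. Along this path, the conjugacy classes of the finite order elements $\rho(c_y)$ are constant. We require $m(\bb)\geq\pi|\bb|/\eps_2$. Proposition \ref{prop:path} and Theorem \ref{thm:propagation} then show that $\rho$ is $h_1$-positive and $\eps_2$-narrow.

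Consider a ramified point of order $m$ and type $\bb$. Two matrices with cyclic vectors and the same characteristic polynomial are conjugate by a map matching the vectors. So every model curve at this point is, in suitable linear coordinates,
\begin{equation}\label{eq:scale}
\eta(t)=\eta_\bb(\pi t/m).
\end{equation}
The coordinates depend on $\rho$, but transversality and nesting do not depend on coordinates. This is why the bounds below are uniform.

\subsection{Transverse types}

\begin{lemma}\label{lem:long}
If $\bb$ is $k$-transverse and $m$ is large in terms of $\bb$, then $D(w')$ is $k$-nested in $D(w)$ for every step $(w,w')$ with winding $j\leq m/2+2$ around this point.
\end{lemma}

\begin{proof}
We may assume that we are in case (b) of Lemma \ref{lem:steps}. If $\pi|\bb|(j+2R)/m\leq\eps_n$, the model curve is positive on $[-R,j+R]$ by Lemma \ref{lem:model}. Then (a) holds and we are done.

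Otherwise, for $m$ large, $t=\pi j/m$ lies in the compact interval $I=[\eps_n/(2|\bb|),\,2\pi/3]$. In the coordinates \eqref{eq:scale}, the diamonds $\Delta[-R,R]$ and $\Delta[j-R,j+R]$ belong to the arcs of $\eta_\bb$ of length $2\pi R/m$ centered at $0$ and $t$. By Lemma \ref{lem:model}, their closures shrink to $\eta_\bb(0)$ and $\eta_\bb(t)$ as $m\to\infty$, uniformly in $t\in I$. Since $W_k$ does not vanish on $I$, for $m$ large every flag in the closure of the second is $k$-transverse to every flag in the closure of the first. Lemma \ref{lem:nested} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}\,(1)]
By a theorem of Kassel and Potrie \cite{KP}, a representation of a hyperbolic group is $P_k$-Anosov if $\log(\lambda_k/\lambda_{k+1})(\rho(\gamma))$ is bounded below by a positive multiple of the stable word length of $\gamma$.

Let $\gamma\in\piY$ have infinite order. The elements of $\Gamma^*$ that map to its conjugacy class are all hyperbolic. Choose one, $\tilde\gamma$, of least translation length $L$. An excursion of its closed geodesic into the horoball of a ramified point of order $m$ has horizontal displacement $u\leq m/2$. Indeed, replacing it by the arc of displacement $u-m$ would otherwise give a shorter closed curve with the same class in $\piY$.

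So all windings along the axis of $\tilde\gamma$ are at most $m/2+2$. This axis therefore has height bounded independently of $\gamma$, and the stable length of $\gamma$ is at most a constant times $L$. Replacing $\tilde\gamma$ by a power, we may assume that $L\geq2$. Join a wall $w$ adapted to the axis to $\tilde\gamma w$ by a chain of $N$ steps. Their lengths are bounded, so $N$ is at least a positive constant times $L$.

By Lemmas \ref{lem:steps} and \ref{lem:long}, each step gives a relatively compact inclusion of the simplices $K_k$. Only finitely many orbits of steps occur. By Birkhoff's theorem, all these inclusions contract the Hilbert metrics by a common factor $\theta<1$. Thus $\rho(\tilde\gamma)$ maps $K_k(D(w))$ into itself and is $\theta^N$-Lipschitz. The spectral radius of its derivative at the fixed point is $\lambda_{k+1}/\lambda_k$. Hence $\log(\lambda_k/\lambda_{k+1})(\rho(\gamma))\geq N\log(1/\theta)$, as required.
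\end{proof}

\subsection{Types with a change of sign}

\begin{proof}[Proof of Theorem \ref{thm:criterion}\,(2)]
Let $c$ generate the stabilizer of a cusp at which $W_k$ changes sign, and let $C=e^Z$ represent $\rho(c)$. Take a wall $w$ adapted to a vector based on the boundary of its horoball. Let $F=\xi(p)$, where $p$ is an endpoint of $w$. For $d$ large in the proof of Lemma \ref{lem:steps}, the axes $c^iw$ with $|i|\leq R+n$ form a cluster, and Lemma \ref{lem:sandwich} gives $F\in\Delta[-R,R]$. So, in the coordinates \eqref{eq:scale}, $F$ tends to $\eta_\bb(0)$ as $m\to\infty$, uniformly in $\rho$. For suitable Pl\"ucker vectors $\nu$ of $F^k$ and $\nu'$ of $F^{n-k}$, we get
\begin{equation}\label{eq:approx}
C^j\nu\wedge\nu'=W_k(\pi j/m)+o(1),\qquad\text{uniformly for }0<j<m .
\end{equation}

Suppose that $\rho$ is $P_k$-Anosov. Its boundary maps $\xi^k$ and $\xi^{n-k}$ on the circle $\partial\piY$ are continuous, equivariant, transverse and dynamics-preserving \cite{GW2}. Since $F$ is the attracting flag of an element of $\rho(\piY)$, they take the values $F^k$ and $F^{n-k}$ at some point $x$. The points $x,cx,\dots,c^{m-1}x$ go once around the circle, in order. Lift $\xi^k$ continuously to $\Lambda^k\R^n\smallsetminus\{0\}$, starting from $\nu$. The lift reaches a positive multiple of $sC\nu$ at $cx$, for some sign $s$, and hence of $s^jC^j\nu$ at $c^jx$. By transversality, $s^jC^j\nu\wedge\nu'$ has constant sign for $0<j<m$.

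For $m$ large, \eqref{eq:approx} applied to two consecutive values of $j$ away from the zeros of $W_k$ gives $s=1$. Then \eqref{eq:approx} contradicts the change of sign of $W_k$.
\end{proof}

\section{Applications}

\subsection{Higher Teichm\"uller spaces without positive representations}\label{sec:examples}

\begin{lemma}\label{lem:types}
For $n\geq4$ and $b\geq1$, the type $(b,1,\dots,1,b)$ is $1$-transverse. For $n=7$ and $b$ large, the type $(1,b,1,1,b,1)$ is $1$-transverse.
\end{lemma}

\begin{proof}
The function $W_1$ is annihilated by $\prod_j(\frac{d}{dt}-\sqrt{-1}\,a_j)$ and vanishes to order $n-1$ at $0$. So it is a non-zero multiple of the function $f$ with Laplace transform $\prod_j(s-\sqrt{-1}\,a_j)^{-1}$. For the trivial type in dimension $p$, this function is $f_p(t)=\sin^{p-1}t/(p-1)!$. Adding a pair of frequencies $\pm\omega$ amounts to convolution on $[0,\infty)$ with $\sin(\omega t)/\omega$. We have $f(\pi-t)=\pm f(t)$, so it suffices to prove that $f>0$ on $(0,\pi/2]$.

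In the first case, set $\omega=n-3+2b$. Since $f_{n-2}(0)=0$, an integration by parts gives
\[
f(t)=\frac1{\omega^2}\int_0^tf_{n-2}'(t-u)\,(1-\cos\omega u)\,du .
\]
This is positive, because $f_{n-2}$ increases on $[0,\pi/2]$.

In the second case, set $\omega=2b+2$ and $\omega'=2b+4$. Since $f_3''(t)=\cos2t$, we find
\[
(\omega\omega')^2f=\cos2t*(1-\cos\omega t)*(1-\cos\omega't).
\]
This is positive on $(0,\pi/4]$. As $b\to\infty$, it converges uniformly on $[0,\pi/2]$ to $\cos2t*t=f_3$. Indeed, the remaining terms are convolutions of $\cos 2t$ with bounded multiples of $\sin\omega t$ and $\sin\omega't$. So it is also positive on $[\pi/4,\pi/2]$ for $b$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Give the chosen point the type $(b,1,\dots,1,b)$, for $b=2,\dots,N+1$, and leave all other points unramified. Let $m_0$ exceed $12|\bb|$ and $m(\bb)$ for these $N$ types. Theorem \ref{thm:ball} provides $N$ components, which are open balls of the dimension of $\Hit(\piY,G)$. The eigenvalues of the rotation distinguish them from each other and from the Hitchin component.

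By Theorem \ref{thm:criterion} and Lemma \ref{lem:types}, their representations are $P_1$-Anosov. So they have discrete image and finite kernel \cite{GW2}. The kernel is trivial because $\piY$ has no non-trivial finite normal subgroup. Finally, a representation whose restriction to a subgroup of finite index is Hitchin is itself Hitchin \cite[Section 2.4]{ALS}.
\end{proof}

\subsection{Zariski density}

\begin{proposition}\label{prop:zariski}
If $Y$ is orientable of positive genus, then the representations in $\Hit_\bb(\piY,G)$ outside a set of measure zero in $\cB_Y$ are Zariski dense.
\end{proposition}

\begin{proof}
Each summand of $\cB_Y$ is non-zero \cite[Section 5.1]{ALS}. So, at a general point $x\in X$, the evaluation map $\cB_Y\to\C^{n-1}$ is onto. For almost every $q$, the eigenvalues of $\phi(q)$ at $x$ then satisfy no rational linear relation other than the vanishing of their sum. The harmonic bundle reduces to the Zariski closure of the representation, so the complexified Lie algebra of that closure contains a conjugate of this matrix. Being algebraic, it contains a Cartan subalgebra of $\mathfrak{sl}(n,\C)$. It acts irreducibly on $\C^n$ by Lemma \ref{lem:stable}. So it is all of $\mathfrak{sl}(n,\C)$.
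\end{proof}

\subsection{Symplectic groups and $\GG$}

\begin{corollary}\label{cor:groups}
Let $H$ be $\PSp(2p,\R)$ with $p\geq2$, or the split group $\GG$, and let $N\geq1$. There is $m_0$ such that, if $Y$ is orientable and has a cone point of order at least $m_0$, then $\Rep(\piY,H)$ contains at least $N$ higher Teichm\"uller spaces whose representations are neither Hitchin nor maximal.
\end{corollary}

\begin{proof}
Embed $H$ in $G$, with $n=2p$ or $n=7$. At the given cone point, use $N$ types $(b,1,\dots,1,b)$ with $b\geq2$ in the first case, and $N$ types $(1,b,1,1,b,1)$ with $b$ large in the second. The torus bundle defining $\cE_\bb$ reduces to the maximal torus of $H_\C$, and $\tilde e$ lies in its Lie algebra. So the origin of $\Hit_\bb(\piY,G)$ is conjugate to a representation into $H$.

The component of this representation in $\Rep(\piY,H)$ maps into $\Hit_\bb(\piY,G)$. By Theorem \ref{thm:criterion} and Lemma \ref{lem:types}, it consists of discrete and faithful representations. It is not a Hitchin component, since Hitchin representations in $H$ are Hitchin in $G$. Different types give different components.

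In the symplectic case, the Toledo invariant on $X$ is, up to sign, $\sum_{i\text{ odd}}\deg\cL_i$, in the normalization where its maximal value is $p\deg K_X$. It lies strictly between $0$ and this value, because $D_1\neq0$.
\end{proof}

By the classification of positive structures \cite{GW}, the positive representations in these groups are Hitchin or maximal. So the components of Corollary \ref{cor:groups} contain none.

\end{document}
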